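\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvg}{div}
\renewcommand{\d}{\,\mathrm{d}}
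\allowdisplaybreaks

\begin{document}

\title[Nonlocal equations with measurable coefficients in Lipschitz domains]{Green function estimates and the Hopf lemma for nonlocal equations with measurable coefficients in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal boundary behavior $d^s$ of solutions to nonlocal equations in divergence form persists almost everywhere when the coefficients are only bounded and measurable and the domain is only Lipschitz. The operators include all fractional powers $(-\dvg A\nabla)^s$ with $A$ symmetric and uniformly elliptic, as well as kernels such as $\gamma(x)\gamma(y)|x-y|^{-n-2s}$. We show that above a Lipschitz graph the classical two-sided Green function estimate holds after a correction by averages of a single $A_\infty$ weight.

For coefficients independent of the vertical variable, this yields a nonlocal version of the Jerison--Kenig theorem, including a Hopf lemma at almost every boundary point. For arbitrary coefficients, it yields $u\asymp d^s$ at almost every boundary point of almost every translate of a Lipschitz domain. An example shows that the estimate does not extend to all kernels comparable to that of the fractional Laplacian.
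\end{abstract}

\maketitle

\section{Introduction}

This article concerns the boundary behavior of solutions to nonlocal elliptic equations when neither the coefficients nor the domain improve under rescaling. Let $n\ge2$ and $s\in(0,1)$. We consider operators in divergence form
\begin{equation}\label{eq:op}
Lu(x)=2\,\mathrm{p.v.}\int_{\R^n}(u(x)-u(y))K(x,y)\d y,
\end{equation}
where
\begin{equation}\label{eq:K}
K(x,y)=K(y,x)=\frac{a(x,y)}{|x-y|^{n+2s}},\qquad \Lambda^{-1}\le a\le\Lambda .
\end{equation}

For $L=(-\Delta)^s$ in a bounded $C^{1,1}$ domain $\Omega$, positive solutions that vanish outside $\Omega$ are comparable to $d^s$, where $d=\dist(\cdot,\partial\Omega)$. The Green function satisfies (see \cite{ChSo98,Kul97})
\begin{equation}\label{eq:classical}
G(x,y)\asymp|x-y|^{2s-n}\Big(1\wedge\frac{d(x)}{|x-y|}\Big)^s\Big(1\wedge\frac{d(y)}{|x-y|}\Big)^s .
\end{equation}
The corresponding regularity theory was developed in \cite{RoSe14,Gru15,RoWe24,GrRo26}. Kim and Weidner \cite{KiWe24} proved \eqref{eq:classical}, the $C^s$ boundary regularity and the Hopf lemma for kernels \eqref{eq:K} with H\"older continuous coefficients in $C^{1,\alpha}$ domains. Parabolic equations and periodic homogenization were treated afterwards in \cite{SvWe25,KNW26}. These results rest on a comparison with a translation invariant problem in a half-space.

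For second order equations there is also a theory which needs no such comparison. Dahlberg \cite{Dah77} proved that harmonic measure in a Lipschitz domain is an $A_\infty$ weight. Jerison and Kenig \cite{JeKe81} proved the same for $-\dvg A\nabla$ above a Lipschitz graph, when $A$ is symmetric, bounded, measurable and independent of the vertical variable. In particular, $G\asymp d$ at almost every boundary point. Some condition on $A$ is needed \cite{CFK81}.

A nonlocal version of Dahlberg's theorem was found recently by Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR26}. Using a Pohozaev identity, they prove two-sided $L^2$ bounds for $G/d^s$ on the level sets of $d$, and they solve the exterior Dirichlet problem in a weighted $L^2$ space. Their operators are translation invariant. This leaves the following question.

\begin{question}\label{question}
Do solutions behave like $d^s$ at almost every point of a Lipschitz boundary when $L$ has bounded measurable coefficients? Is there a nonlocal Jerison--Kenig theorem?
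\end{question}

We answer it for two standard ways of building a nonlocal operator from measurable coefficients.
\begin{itemize}
\item[(I)] \emph{Fractional powers.} $L=(-\dvg A\nabla)^s$, where the power is taken in $\R^n$, and $A$ is a measurable symmetric matrix with $\Lambda^{-1}I\le A\le\Lambda I$. Such an operator has the form \eqref{eq:op}, \eqref{eq:K}, with another $\Lambda$ (see \cite{CaSt16}).
\item[(II)] \emph{Kernels with coefficient fields.} $a(x,y)=\mathbf a\big(x,y,\frac{y-x}{|y-x|}\big)$, where for all $x,y\in\R^n$ and $\theta\in\mathbb S^{n-1}$
\[
\mathbf a(x,y,\theta)=\mathbf a(y,x,-\theta)=\sum_{j=1}^\infty f_j(x)g_j(y)S_j(\theta)\ge\Lambda^{-1}.
\]
Here $f_j,g_j$ are measurable and $\sum_j\sup|f_j|\sup|g_j|\,\|S_j\|_{C^1}\le\Lambda$.
\end{itemize}
By Fourier expansion, (II) contains every $\mathbf a=F(A(x),A(y),\theta)$ with the required symmetry, where $A$ is measurable with values in a compact subset of some $\R^N$ and $F$ is smooth and positive. Examples are
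\[
\frac{\gamma(x)\gamma(y)}{|x-y|^{n+2s}},\qquad\frac{\gamma(x)+\gamma(y)}{|x-y|^{n+2s}},\qquad\big((A(x)+A(y))(x-y)\cdot(x-y)\big)^{-\frac{n+2s}2}.
\]
We assume no continuity and no smallness of the coefficients.

\subsection{Two-sided Green function estimates}

Let $\varphi:\R^{n-1}\to\R$ be Lipschitz, and set
\[
\Omega=\{x_n>\varphi(x')\},\qquad\Omega_\tau=\Omega+\tau e_n,\qquad d_\tau=\dist(\cdot,\partial\Omega_\tau).
\]
Let $G_\tau$ be the Green function of $L$ in $\Omega_\tau$ with zero exterior condition. We write $(w)_{r,x}=\fint_{B_r(x)}w$. Recall that a weight $w$ belongs to $A_\infty$ if $(w^q)_{r,x}^{1/q}\le C(w)_{r,x}$ for some $q>1$ and all balls. Such a weight is doubling, and it is positive almost everywhere.

\begin{theorem}\label{thm:green}
Let $L$ be of class \textup{(I)} or \textup{(II)}. There is $w\in A_\infty(\R^n)$ such that for every $\tau\in\R$ and all $x,y\in\Omega_\tau$
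\begin{equation}\label{eq:green}
G_\tau(x,y)\asymp|x-y|^{2s-n}\,\Theta_\tau(x,|x-y|)\,\Theta_\tau(y,|x-y|),
\end{equation}
where
\[
\Theta_\tau(x,r)=\Big(1\wedge\frac{d_\tau(x)}r\Big)^s\Big(\frac{(w)_{d_\tau(x)\wedge r,\,x}}{(w)_{r,x}}\Big)^{1/2}.
\]
If the coefficients do not depend on $x_n$, then neither does $w$. All constants, including those of $w$, depend only on $n,s,\Lambda$ and $\|\nabla\varphi\|_\infty$.
\end{theorem}

For $w\equiv1$, this is \eqref{eq:classical}. The weight cannot be omitted, as the fractional Laplacian in a cone shows. The substance of the theorem is that the correction comes from a locally integrable function which is positive almost everywhere, in a quantitative and scale invariant way. A matching estimate for the Poisson kernel is given in Corollary~\ref{cor:poisson}.

\subsection{Optimal boundary behavior}

We call $u$ a \emph{positive solution in $(D,B)$} if $u\in H^s_{\rm loc}(B)\cap L^1((1+|x|)^{-n-2s}\d x)$, $u\ge0$ in $\R^n$, $u\not\equiv0$, and in the weak sense
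\[
Lu=0\ \text{ in }D\cap B,\qquad u=0\ \text{ in }B\setminus D .
\]
The first consequence is a nonlocal Jerison--Kenig theorem.

\begin{theorem}\label{thm:JK}
Let $L$ be of class \textup{(I)} or \textup{(II)}, with coefficients independent of $x_n$. Let $\varphi(0)=0$, and let $u$ be a positive solution in $(\Omega,B_1)$ with $u(e_n/2)=1$. Given $N>1$, put $\Gamma(z)=\{x\in\Omega\cap B_{1/2}:|x-z|\le Nd(x)\}$. Then
\[
\int_{\partial\Omega\cap B_{1/2}}\bigg[\sup_{\Gamma(z)}\Big(\frac u{d^s}\Big)^{2+\eta}+\sup_{\Gamma(z)}\Big(\frac{d^s}u\Big)^{\eta}\bigg]\d\mathcal H^{n-1}(z)\le C,
\]
where $\eta>0$ and $C$ depend only on $n,s,\Lambda,\|\nabla\varphi\|_\infty$ and $N$.
\end{theorem}

The first term is the optimal $C^s$ bound at almost every point. The second is the Hopf lemma at almost every point. It does not follow from $L^2$ bounds on level sets, which allow $(u/d^s)^2$ to concentrate on a null set.

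For a generic position of the domain, the coefficients may depend on all variables.

\begin{theorem}\label{thm:generic}
Let $L$ be of class \textup{(I)} or \textup{(II)}, and let $D$ be a bounded Lipschitz domain. For almost every $h\in\R^n$, the following holds at $\mathcal H^{n-1}$-almost every $z\in\partial(D+h)$. Every positive solution $u$ in $(D+h,B_r(z))$, with any $r>0$, satisfies
\[
0<\liminf_{x\to z}\frac{u(x)}{d(x)^s}\le\limsup_{x\to z}\frac{u(x)}{d(x)^s}<\infty,
\]
where $d=\dist(\cdot,\partial(D+h))$ and $x\to z$ nontangentially.
\end{theorem}

Exceptional translates do occur. If $a(x,y)=\gamma(x)\gamma(y)$ and $\gamma$ jumps across $\partial D$, then the equation contains a critical Hardy potential, and the boundary exponent is not $s$ (see \cite{CKSV20}). It also matters that the kernel comes from coefficients.

\begin{proposition}\label{prop:counter}
There is a kernel satisfying \eqref{eq:K} and $K(x+he_n,y+he_n)=K(x,y)$ for all $h\in\R$ such that, for $\varphi\equiv0$, the estimate \eqref{eq:green} fails for every positive $w\in L^1_{\rm loc}(\R^n)$.
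\end{proposition}

\begin{remark}
We prove Theorem~\ref{thm:green} under a general Carleson condition on $K$ (Definition~\ref{def:carleson}). It requires the frozen kernels to be homogeneous, so our results do not contain those of \cite{KiWe24}. In (II) we assume $C^1$ dependence on the direction, which \cite{CFR26} does not need. We do not prove that $u/d^s$ has a limit, and we do not track constants as $s\to1$.
\end{remark}

\subsection{Strategy of the proof}

In the local theory, $G/d$ is controlled in $L^2$ by the Rellich identity. It is controlled from below in $L^1$ because elliptic measure has mass one. In the nonlocal case the second fact is lost, since harmonic measure does not live on the boundary. Our main task is to replace it. We flatten the graph and study solutions $u_\tau$ in all half-spaces $\{x_n>\tau\}$ at the same time.

\subsubsection{An averaged $C^s$ estimate}
The differences $u_\tau-u_{\tau'}$ over disjoint intervals are orthogonal for the energy. This bounds the mean of $(u_\tau/d^s)^2$ over $x'$ and $\tau$. This step is short and works for every kernel \eqref{eq:K}. It is a soft form of Hadamard's variational formula (cf.\ \cite{DFW21}), and is related to the translation method of \cite{Sav98,BoNo23}.

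\subsubsection{An averaged Hopf lemma}
The main step is a lower bound for the mean of $\log(u_\tau/d^s)$. We choose trial functions $h_\tau\asymp d^s$ and test the equation with
\[
-\,h_\tau\,\partial_\tau h_\tau/u_\tau .
\]
The functions $h_\tau$ are not barriers, and the errors $Lh_\tau$ need not be summable over scales. However, they enter only through $\cE(h_\tau,\partial_\tau h_\tau)$, which is a derivative in $\tau$. What remains is a positive quadratic term and a linear term in $\log(u_\tau/h_\tau)$. We write the linear term as a flux along straight lines, and normalize $h_\tau$ so that the total flux is constant. Together, the two averaged estimates give a reverse Jensen inequality, which characterizes $A_\infty$.

Dividing by the solution is the classical device of Picone and Moser. For local operators of Dahlberg--Kenig--Pipher type \cite{KePi01}, Carleson estimates comparing $G$ with the distance were proved in \cite{DLM22,FLM24}, and they guided our choice of the quantity to estimate.

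\subsubsection{Freezing measurable coefficients}
The quadratic term absorbs errors that are square summable over scales, even when they are measured in a negative Sobolev norm. In such a norm, \emph{every} bounded function has square summable oscillation. This settles class (II). For class (I), we prove that the heat kernel of an arbitrary symmetric elliptic operator is Gaussian up to a square summable error (Proposition~\ref{prop:heat}). Here we use corrected coordinates, as in homogenization \cite{KiVa86} and in the Kato problem \cite{AHLMT02}.

\subsection{Outline}
Section~\ref{sec:prelim} recalls known estimates and introduces the Carleson condition, which we verify in Section~\ref{sec:freeze}. The two averaged estimates are proved in Section~\ref{sec:hopf}. In Section~\ref{sec:green} we construct $w$ and prove the three theorems. Section~\ref{sec:counter} contains the counterexample.

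\section{Preliminaries}\label{sec:prelim}

We write $H_\tau=\{x_n>\tau\}$ and $\|\cdot\|_2=\|\cdot\|_{L^2(\R^n)}$. For a pair of points $(x,y)$ we always set
\[
k=y-x,\qquad\theta=k/|k|,\qquad\delta F=F(y)-F(x).
\]
The energy is $\cE(u,v)=\iint\delta u\,\delta v\,K\d x\d y$. Constants depend only on $n,s,\Lambda,\|\nabla\varphi\|_\infty$ and, where it is assumed, on the constants in the Carleson condition.

\subsection{Known results for weak solutions}

\begin{proposition}\label{prop:known}
Let $K$ satisfy \eqref{eq:K}.
\begin{itemize}
\item[(i)] If $u\ge0$ in $\R^n$ and $Lu=0$ in $B_{2r}(x_0)$, then for $x\in B_r(x_0)$
\[
u(x)\asymp r^{2s}\int_{\R^n}\frac{u(y)\d y}{(r+|y-x_0|)^{n+2s}},\qquad[u]^2_{H^s(B_r(x_0))}\le Cr^{n-2s}u(x)^2 .
\]
\item[(ii)] There is $\gamma>0$ such that every positive solution in $(H_\tau,B_{2r}(z))$, $z\in\partial H_\tau$, satisfies $u(x)\le C\big(\frac{x_n-\tau}r\big)^\gamma u(z+re_n)$ in $H_\tau\cap B_r(z)$.
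\item[(iii)] If $D$ is Lipschitz, $z\in\partial D$, and $u,v$ are positive solutions in $(D,B_{2r}(z))$, then $u(x)v(y)\le Cu(y)v(x)$ for $x,y\in D\cap B_{3r/2}(z)$.
\item[(iv)] The Green function $G_D$ is symmetric and increases with $D$. The function $G_D(\cdot,y)$ is a positive solution away from $y$. Moreover $G_D(x,y)\le C|x-y|^{2s-n}$, and $G_D(x,y)\ge c|x-y|^{2s-n}$ if $|x-y|\le d(x)\wedge d(y)$.
\end{itemize}
\end{proposition}

For (i) see \cite{DKP14,DKP16}. Part (ii) follows from (i) and \cite{KKP16}. For (iv) see \cite{KKL23,ChKu03}. Part (iii) is \cite[Corollary~1.7 and Example~4.4(i)]{CaCh24}. It is stated there for regular harmonic functions of the jump process generated by $-L$; see \cite{Che09} for the equivalence of the probabilistic and analytic notions.

\subsection{A Carleson condition}

A function $\beta:(0,\infty)\to[0,\infty)$ is \emph{square summable} if
\[
\|\beta\|_*^2:=\sum_{j\in\mathbb Z}\ \sup_{2^j\le r\le2^{j+1}}\beta(r)^2<\infty .
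\]
The letter $\beta$ denotes a function with $\|\beta\|_*\le C$, which may change from line to line. Dilations are uniformly bounded for $\|\cdot\|_*$. Hence $r\mapsto\int\beta(\varrho r)f(\varrho)\d\varrho$ is square summable whenever $f\ge0$ is integrable. We use this without comment.

A bounded, locally Lipschitz function $F$ on $\R^n\times(0,\infty)$ is \emph{slowly varying} if
\[
r|\nabla_{x,r}F|\le C,\qquad\|r\nabla_{x,r}F(\cdot,r)\|_2\le\beta(r).
\]
If $F$ also depends on $\theta$, we take the supremum over $\theta$ inside the norm. Smooth functions of slowly varying functions are slowly varying. By Plancherel's theorem, $f_r=e^{r^2\Delta}f$ is slowly varying if $f$ is bounded and constant outside a fixed ball.

Let $r,r'\in[R_-,R_+]$ and $|v|\le R_+$. Moving to scale $R_+$, translating, and moving back, we get
\begin{equation}\label{eq:slow}
\|F(\cdot+v,r')-F(\cdot,r)\|_2\le\int_{R_-/2}^{2R_+}\beta(\ell)\frac{\d\ell}\ell .
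\end{equation}
If $|v|,|r-r'|\le r/2$, the right-hand side may be multiplied by $(|v|+|r-r'|)/r$.

Let $\d\fm=|k|^{-n}\d x\d y$ and $\sigma=s/8$. For a function $\Psi(x,y)$ we define
\[
\|\Psi\|_\sigma^2=\iint\bigg(|\Psi|^2+\int_{|v|<|k|/4}\big(|\Psi(x+v,y)-\Psi|^2+|\Psi(x,y+v)-\Psi|^2\big)\Big(\frac{|k|}{|v|}\Big)^{2\sigma}\frac{\d v}{|v|^n}\bigg)\d\fm .
\]
Multiplication by a function $\mu$ with $|\mu|+|k||\nabla\mu|\le C$ is bounded for this norm. The increments with $|v|\ge c|k|$ are controlled by the first term. Hence a bi-Lipschitz change of variables, applied to both $x$ and $y$, is bounded as well.

\begin{definition}\label{def:carleson}
A \emph{profile} is a slowly varying function $\bar a(x,r,\theta)\asymp1$ that is even and uniformly Lipschitz in $\theta\in\mathbb S^{n-1}$. A kernel \eqref{eq:K} satisfies the \emph{Carleson condition in $B_R$} if there is a profile such that
\begin{equation}\label{eq:carleson}
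\bigg|\iint\big(a(x,y)-\bar a(x,|k|,\theta)\big)\Psi\d\fm\bigg|\le C\|\Psi\|_\sigma
\end{equation}
for all $\Psi\in L^1(\fm)$ supported in $B_R\times B_R$. It satisfies the \emph{Carleson condition} if all rescalings $a(x_0+r\,\cdot,x_0+r\,\cdot)$ satisfy it in $B_3$ with uniform constants.
\end{definition}

Note that \eqref{eq:carleson} holds if $a-\bar a$ is bounded in $L^2(B_R\times B_R,\fm)$.

\section{Freezing estimates for measurable coefficients}\label{sec:freeze}

Let $\Phi(x)=x+\varphi(x')e_n$. This map is bi-Lipschitz, preserves Lebesgue measure, commutes with vertical translations, and maps $H_\tau$ onto $\Omega_\tau$. It transforms $K$ into $K^\Phi(x,y)=K(\Phi(x),\Phi(y))$, which satisfies \eqref{eq:K} with another $\Lambda$. In this section we prove the following result.

\begin{proposition}\label{prop:carleson}
If $L$ is of class \textup{(I)} or \textup{(II)}, then $K^\Phi$ satisfies the Carleson condition.
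\end{proposition}

The two classes and the Lipschitz constant are invariant under translations and dilations. It therefore suffices to assume $\varphi(0)=0$ and to verify the condition in $B_3$. We fix $R=3(1+\|\nabla\varphi\|_\infty)$. We first show that $K$ itself satisfies the condition in $B_R$, with a $C^1$ profile.

\subsection{Kernels with coefficient fields}

Let $L$ be of class (II). Outside $B_R$ we replace $f_j,g_j$ by $f_j(0),g_j(0)$, which preserves the assumptions. Set
\[
\bar a(x,r,\theta)=\sum_j(f_j)_r(x)\,(g_j)_r(x)\,S_j(\theta).
\]
This is an average of $\mathbf a(\cdot,\cdot,\theta)$ for a symmetric probability measure. Hence it is even in $\theta$ and bounded below, and it is a profile.

It suffices to prove \eqref{eq:carleson} for one summand, with $|f|,|g|,\|S\|_{C^1}\le1$. Choose $\zeta\in C_c^\infty(1,2)$ with $\int\zeta(|k|/r)\frac{\d r}r=1$, insert this identity, and write
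\[
f(x)g(y)-(f_{|k|}g_{|k|})(x)=(f-f_r)(x)\,g(y)+f_r(x)\,(g-g_r)(y)+\big[f_r(x)g_r(y)-(f_{|k|}g_{|k|})(x)\big].
\]
By \eqref{eq:slow}, the bracket contributes a function bounded in $L^2(\fm)$. The first term contributes
\[
\int_0^\infty\!\!\int(f-f_r)\,\Xi_r\d x\frac{\d r}r,\qquad\Xi_r(x)=\int\zeta(|k|/r)S(\theta)\Psi(x,y)g(y)\frac{\d y}{|k|^n}.
\]
By the Cauchy--Schwarz inequality in $y$,
\[
\int_0^\infty\bigg(\|\Xi_r\|_2^2+\int_{|v|<r/8}\|\Xi_r(\cdot+v)-\Xi_r\|_2^2\Big(\frac r{|v|}\Big)^{2\sigma}\frac{\d v}{|v|^n}\bigg)\frac{\d r}r\le C\|\Psi\|_\sigma^2 .
\]
The expression in parentheses is comparable to $\int(1+r|\xi|)^{2\sigma}|\widehat\Xi_r|^2\d\xi$. Moreover, $\|f-f(0)\|_2\le C$ and
\[
\int_0^\infty\big(1-e^{-r^2|\xi|^2}\big)^2(1+r|\xi|)^{-2\sigma}\frac{\d r}r\le C .
\]
By Plancherel's theorem, the first term is thus at most $C\|\Psi\|_\sigma$. The second is treated in the same way, with $x$ and $y$ exchanged. This proves \eqref{eq:carleson} for class (II).

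\subsection{Fractional powers}

Let $\cA=-\dvg A\nabla$ and $P_t=e^{-t\cA}$, with kernel $p_t(x,y)$. For a constant matrix $Q$, let $p_t^Q(x-y)$ be the corresponding Gaussian kernel. Put $\cG_t(x)=t^{-n/2}e^{-|x|/\sqrt t}$. We write $F\prec_t\cG$ if
\[
|F(\xi)|+t^{\gamma/2}[F]_{C^\gamma(B_{\sqrt t}(\xi))}\le C\cG(\xi)\qquad\text{for all }\xi\in\R^n .
\]
By \cite{Nas58,Aro67,Dav97}, $p_t$ and $t\partial_tp_t$ have Gaussian upper bounds, and $p_t(x,\cdot)\prec_t\cG_t(\cdot-x)$ for some $\gamma\in(0,1)$.

\begin{proposition}\label{prop:heat}
Let $A$ be as in \textup{(I)}, with $A=I$ outside $B_{2R}$. There are uniformly elliptic symmetric matrices $\bA_t(x)$ and functions $\alpha_t\ge0$ with the following properties. The map $(x,r)\mapsto\bA_{r^2}(x)$ is $C^1$ and slowly varying, $\|\alpha_t\|_2\le\beta(t)$, and for all $T>0$
\[
\big|p_{2T}(x,y)-p_{2T}^{\bA_T(x)}(x-y)\big|\le C\cG_{4T}(x-y)\big(\alpha_T(x)+\alpha_T(y)+|\bA_T(x)-\bA_T(y)|\big).
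\]
\end{proposition}

\begin{proof}
\emph{Step 1: Corrected coordinates.} Let $X_t(x)=\int p_t(x,y)\,y\d y$ and $Y_t=\partial_tX_t=-\cA X_t$. The heat kernel bounds and the Caccioppoli inequality give
\begin{equation}\label{eq:X}
|X_t(x)-x|+t|Y_t(x)|+t^{\gamma/2}[X_t]_{C^\gamma(B_{\sqrt t}(x))}\le C\sqrt t,\qquad\fint_{B_r(x)}|\nabla X_t|^2\le C\quad(r\ge\sqrt t).
\end{equation}
We have $Y_t=P_t\dvg(A-I)=\cA^{1/2}P_tF_0$, where $F_0=\cA^{-1/2}\dvg(A-I)$. Since $A$ is symmetric, $\|F_0\|_2\le C\|A-I\|_2\le C$. The spectral theorem yields
\begin{equation}\label{eq:Y}
\|\nabla X_t-I\|_2\le C,\qquad\sqrt t\,\|Y_t\|_2+t\|\nabla Y_t\|_2\le\beta(t).
\end{equation}

\emph{Step 2: The matrices.} Define
\[
q_t^{ij}=A\nabla X_t^i\cdot\nabla X_t^j,\qquad\mathbf B_t=e^{t\Delta}q_t,\qquad\bA_t=e^{2t\Delta}q_t .
\]
By \eqref{eq:X}, $\bA_t$ and $\mathbf B_t$ are bounded. The mean of $\nabla X_t$ on $B_{N\sqrt t}(x)$ is $I+O(1/N)$. Taking $N$ large shows that $\bA_t\ge cI$.

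Since $\dvg A\nabla X=Y$, we have
\begin{equation}\label{eq:q}
\partial_tq^{ij}=A\nabla Y^i\cdot\nabla X^j+A\nabla Y^j\cdot\nabla X^i=\dvg\big(Y^iA\nabla X^j+Y^jA\nabla X^i\big)-2Y^iY^j .
\end{equation}
By \eqref{eq:X}, $e^{t\Delta}(|f||\nabla X_\ell|)\le C(e^{t\Delta}f^2)^{1/2}$ for $\ell\le t$ and any $f$. Therefore
\[
\partial_t\mathbf B=\Delta\mathbf B+\dvg\mathbf f-\mathbf g,\qquad\text{with}\quad\|\mathbf f_t\|_2^2+\|\mathbf g_t\|_{L^1}\le C\|Y_t\|_2^2 .
\]
By \eqref{eq:Y}, $q_t-I$ is bounded in $L^1+L^2$. As $\mathbf B_t$ is bounded, this gives $\|\mathbf B_t-I\|_2\le C$. We test the equation with the bounded function $\mathbf B-I$ and use \eqref{eq:Y}. We obtain
\[
\int_0^\infty\|\nabla\mathbf B_t\|_2^2\d t\le C .
\]
For $t_1\in[t/2,t]$,
\[
\bA_t=e^{(2t-t_1)\Delta}\mathbf B_{t_1}+e^{t\Delta}\int_{t_1}^te^{t\Delta}\partial_\ell q_\ell\d\ell,\qquad\|e^{t\Delta}\partial_\ell q_\ell\|_2\le C\|\nabla Y_\ell\|_2 .
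\]
Averaging over $t_1$ gives $\sqrt t\|\nabla\bA_t\|_2+t\|\nabla^2\bA_t\|_2\le\beta(t)$. Since $\partial_t\bA=2\Delta\bA+e^{2t\Delta}\partial_tq$, we also have $t\|\partial_t\bA_t\|_2\le\beta(t)$. The bound $\sqrt t|\nabla\bA|+t|\partial_t\bA|\le C$ follows from \eqref{eq:X} and the last expression in \eqref{eq:q}. Thus $\bA_{r^2}$ is slowly varying.

\emph{Step 3: $q_t$ is weakly close to $\bA_t$.} We claim that there are functions $E_t\ge0$ with $\|E_t\|_2\le\beta(t)$ such that
\begin{equation}\label{eq:qweak}
\bigg|\int(q_t-\bA_t)F\d\xi\bigg|\le C\int E_t\,\cG\d\xi
\end{equation}
whenever $F\prec_t\cG$ for an integrable $\cG>0$ with $|\nabla\log\cG|\le2/\sqrt t$. Indeed,
\[
\int(q_t-\bA_t)F=\int_0^{2t}\!\!\int\nabla e^{\ell\Delta/2}q_t\cdot\nabla e^{\ell\Delta/2}F\d\xi\d\ell,\qquad|\nabla e^{\ell\Delta/2}F|\le C\ell^{-1/2}(\ell/t)^{\gamma/2}\cG .
\]
We split $e^{\ell\Delta/2}q_t=\bA_{\ell/4}+e^{\ell\Delta/2}(q_t-q_{\ell/4})$. By \eqref{eq:X},
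\[
\int\sqrt\ell\,|\nabla e^{\ell\Delta/2}(q_t-q_{\ell/4})|\,\cG\le C\int|q_t-q_{\ell/4}|\,\cG\le C\int\Big(\fint_{B_{\sqrt t}(\xi)}|\nabla X_t-\nabla X_{\ell/4}|^2\Big)^{1/2}\cG(\xi)\d\xi .
\]
So \eqref{eq:qweak} holds with
\[
E_t(\xi)=\int_0^{2t}\Big(\frac\ell t\Big)^{\gamma/2}\bigg[\sqrt\ell\,|\nabla\bA_{\ell/4}(\xi)|+\Big(\fint_{B_{\sqrt t}(\xi)}|\nabla X_t-\nabla X_{\ell/4}|^2\Big)^{1/2}\bigg]\frac{\d\ell}\ell .
\]
The bound on $\|E_t\|_2$ follows from Step 2, \eqref{eq:Y}, and $\|\nabla X_t-\nabla X_{\ell/4}\|_2\le\int_{\ell/4}^t\|\nabla Y\|_2$.

\emph{Step 4: A central limit theorem.} Let $Q$ be one of the values of $\bA$, and let $\phi\prec_T\cG_T(\cdot-x)$. For $0<t<T$ put
\[
v(t,\cdot)=p^Q_{T-t}*\phi,\qquad t_*=t\wedge(T-t),\qquad\varkappa(t)=T^{-\gamma/2}(T-t)^{\gamma/2-1}.
\]
Then
\[
T^{-1/2}|\nabla v|+|\nabla^2v|+\sqrt{T-t}\,|\nabla^3v|\le C\varkappa(t)\,\cG_T(\cdot-x).
\]
We differentiate $P_t[v(t,X_{t_*})](y)$ in $t$. Since $\partial_tv=-Q:\nabla^2v$, the chain rule gives
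\begin{multline*}
P_T\phi(y)-p_T^Q*\phi(y)\\
=\int_0^T\!\!\int p_t(y,\xi)\Big[(q_{t_*}-Q):\nabla^2v(t,X_{t_*})+2\cdot\1_{\{t<T/2\}}Y_t\cdot\nabla v(t,X_{t_*})\Big]\d\xi\d t .
\end{multline*}
By \eqref{eq:X},
\[
p_t(y,\cdot)\,\nabla^2v(t,X_{t_*})\prec_{t_*}\varkappa(t)\,\cG_t(\cdot-y)\,\cG_T(\cdot-x).
\]
Moreover, $\cG_t(\xi-y)\cG_T(\xi-x)\le C\cG_{4t}(\xi-y)\cG_{4T}(x-y)$. Hence \eqref{eq:qweak} implies
\begin{equation}\label{eq:clt}
|P_T\phi(y)-p_T^Q*\phi(y)|\le C\cG_{4T}(x-y)\big(\alpha_T(y)+|\bA_T(y)-Q|\big),
\end{equation}
where
\[
\alpha_T(y)=\int_0^T\varkappa(t)\int\cG_{4t}(\xi-y)\Big[E_{t_*}(\xi)+|\bA_{t_*}(\xi)-\bA_T(y)|+\sqrt T\,|Y_t(\xi)|\Big]\d\xi\d t .
\]
By Minkowski's inequality,
\[
\|\alpha_T\|_2\le\int_0^T\varkappa(t)\bigg[\beta(t_*)+\beta(T)+\int_{t_*}^T\beta(\ell)\frac{\d\ell}\ell+\sqrt{T/t}\,\beta(t)\bigg]\d t ,
\]
and the right-hand side is square summable in $T$.

Finally, let $Q=\bA_T(x)$, $\phi_1=p_T(x,\cdot)$ and $\phi_2=p_T^Q(\cdot-y)$. Since $p_T^Q*\phi_1(y)=P_T\phi_2(x)$,
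\[
p_{2T}(x,y)-p^Q_{2T}(x-y)=(P_T\phi_1-p_T^Q*\phi_1)(y)+(P_T\phi_2-p_T^Q*\phi_2)(x).
\]
We apply \eqref{eq:clt} to both terms.
\end{proof}

Now let $L=\cA^s$, so that $K=c_0\int_0^\infty p_t\,t^{-1-s}\d t$ with $c_0=c_0(s)$. Replacing $A$ by $I$ outside $B_{2R}$ changes $p_t$ on $B_R\times B_R$ by at most $Ce^{-c/t}$, by the maximum principle. It therefore changes $a$ by at most $C|k|^{n+2s}$, which is bounded in $L^2(B_R\times B_R,\fm)$. So we may apply Proposition~\ref{prop:heat}. Define the profile
\[
\bar a(x,r,\theta)=c_0\int_0^\infty p_t^{\bA_{r^2}(x)}(\theta)\,t^{-1-s}\d t .
\]
By scaling,
\[
a(x,x+k)-\bar a(x,|k|,\theta)=c_0|k|^{n+2s}\int_0^\infty\Big(p_t(x,x+k)-p_t^{\bA_{|k|^2}(x)}(k)\Big)t^{-1-s}\d t .
\]
Substitute $t=2\varrho|k|^2$. By Proposition~\ref{prop:heat}, the norm of this function in $L^2(\d x)$ is at most
\[
\int_0^\infty\varrho^{-\frac n2-s}e^{-c/\sqrt\varrho}\bigg[(1+\varrho^{-1/2})\beta(\varrho|k|^2)+\bigg|\int_1^\varrho\beta(\ell|k|^2)\frac{\d\ell}\ell\bigg|\bigg]\frac{\d\varrho}\varrho .
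\]
This is square summable in $|k|$. Hence $\|a-\bar a\|_{L^2(\fm)}\le C$, and \eqref{eq:carleson} holds for class (I).

\subsection{Flattening the boundary}

\begin{proof}[Proof of Proposition~\ref{prop:carleson}]
Let $\bar a$ be the profile of $K$ in $B_R$. Put $\tilde k=\Phi(y)-\Phi(x)$ and $\mu=(|k|/|\tilde k|)^{n+2s}$. The coefficient of $K^\Phi$ is $\mu\,a(\Phi(x),\Phi(y))$, and $|\mu|+|k||\nabla\mu|\le C$. By the two invariance properties of $\|\cdot\|_\sigma$, we may replace this coefficient in \eqref{eq:carleson} by
\[
a_1(x,y)=\mu\,\bar a\big(\Phi(x),|\tilde k|,\tilde k/|\tilde k|\big).
\]
Let $g(x)=\1_{B_3}(x)\nabla\varphi(x')$ and $T_{x,r}\theta=\theta+(g_r(x)\cdot\theta')e_n$. Then
\[
\bar a^\Phi(x,r,\theta)=|T_{x,r}\theta|^{-n-2s}\,\bar a\big(\Phi(x),r,T_{x,r}\theta/|T_{x,r}\theta|\big)
\]
is a profile. Almost everywhere in $B_3\times B_3$,
\[
|a_1(x,y)-\bar a^\Phi(x,|k|,\theta)|\le C\int_{|k|/C}^{C|k|}\sup_\theta|\partial_r\bar a(\Phi(x),r,\theta)|\d r+C\bigg|\int_0^1g(x+\ell k)\d\ell-g_{|k|}(x)\bigg| .
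\]
The first term is bounded in $L^2(\fm)$ because $\bar a$ is slowly varying. For the second, which is of the type studied in \cite{Dor85}, we use Plancherel's theorem and
\[
\int_{\R^n}\bigg|\int_0^1e^{i\ell k\cdot\xi}\d\ell-e^{-|k|^2|\xi|^2}\bigg|^2\frac{\d k}{|k|^n}\le C .
\]
Indeed, the spherical mean of the squared modulus is at most $C\min\{|k||\xi|,(|k||\xi|)^{-1}\}$.
\end{proof}

\section{Averaged boundary regularity and Hopf lemma}\label{sec:hopf}

Let $K$ satisfy \eqref{eq:K}. For $|\tau|\le4$, let $u_\tau$ be the weak solution to
\begin{equation}\label{eq:utau}
Lu_\tau=\1_{B_1(50e_n)}\ \text{ in }H_\tau\cap B_{100},\qquad u_\tau=0\ \text{ elsewhere}.
\end{equation}
It is a positive solution in $(H_\tau,B_{40})$. By Proposition~\ref{prop:known}, $u_\tau\asymp1$ in $H_{\tau+1/2}\cap B_{20}$, and $\cE(u_\tau,u_\tau)\le C$. For $0<\eps<1/100$ define
\[
\rho_\eps(z)=\eps^{-2s}\,u_{z_n}(z+\eps e_n)^2 .
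\]
The following theorem is the core of the article. Its constants do not depend on $\eps$.

\begin{theorem}\label{thm:core}
We have $\int_{B_2}\rho_\eps\d z\le C$. If $K$ satisfies the Carleson condition in $B_3$, then also
\[
\int_{B_1}\log\rho_\eps\d z\ge-C .
\]
\end{theorem}

\subsection{The upper bound}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:core}]
Let $e(\tau)=\cE(u_\tau,u_\tau)$ and $v=u_\tau-u_{\tau+2\eps}$. Testing both equations with $u_{\tau+2\eps}$ shows that $\cE(v,v)=e(\tau)-e(\tau+2\eps)$. The function $v$ vanishes outside $H_\tau$ and equals $u_\tau$ in $H_\tau\setminus H_{\tau+2\eps}$. We keep only the interaction of these two sets, and use the Harnack inequality:
\[
e(\tau)-e(\tau+2\eps)\ge c\,\eps^{-2s}\int_{H_\tau\setminus H_{\tau+2\eps}}u_\tau^2\d x\ge c\,\eps\int_{|z'|<2}\rho_\eps(z',\tau)\d z' .
\]
The integral of the left-hand side over $|\tau|<2$ is at most $2\eps\,e(-2)\le C\eps$.
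\end{proof}

\subsection{The trial functions}

From now on, $\bar a$ is a profile for $K$ in $B_3$. We write $t=x_n-\tau$ and $t'=y_n-\tau$, and we usually suppress the index $\tau$.

For $p\in\R^{n-1}$ let $e_p=(p,1)$, $\theta_p=e_p/|e_p|$ and $\d\pi(p)=|e_p|^{-n-2s}\d p$. Define the slowly varying functions
\begin{equation}\label{eq:b}
\kappa(x,r)=\int\bar a(x,r,\theta_p)\d\pi(p),\qquad b=\frac{\bar a}\kappa,\qquad\text{so that}\quad\int b(x,r,\theta_p)\d\pi(p)=1 .
\end{equation}
We need a smooth version of $\kappa^{-1/2}$. Let $\kappa_1(\cdot,r)$ be a mollification of $\log\kappa(\cdot,r)$ at scale $r$. Fix a probability density $\phi\in C_c^\infty(0,1)$, and set
\[
\log m(x,r)=-\frac12\int\kappa_1(x,re^{N\ell})\phi(\ell)\d\ell,\qquad\tilde m=m+\frac rs\,\partial_rm .
\]
Integration by parts gives $|r\partial_r\log m|\le C/N$. We fix $N$ so large that $\tilde m\asymp m\asymp1$. Both $m$ and $\tilde m$ are slowly varying, and by \eqref{eq:slow}
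\begin{equation}\label{eq:m}
\|(m^2\kappa-1)(\cdot,r)\|_2+\|(\tilde m-m)(\cdot,r)\|_2\le\beta(r).
\end{equation}

Fix a smooth nondecreasing function $\vartheta$ with $\vartheta=2$ on $(-\infty,1]$ and $\vartheta(t)=t$ on $[3,\infty)$. Put $\hat t=\eps\vartheta(t/\eps)$, and define on $\R^n$
\[
h_\tau(x)=m(x,\hat t\,)\,\hat t^{\,s},\qquad h'_\tau=-\partial_\tau h_\tau\ge0 .
\]
Then $h'=0$ for $t\le\eps$. For $t\ge3\eps$ we have $h=m(x,t)t^s$ and $h'=s\,\tilde m(x,t)t^{s-1}$.

Let $W^0=\log(u_\tau/h_\tau)$, and let $\overline W(x')$ be a mollification of $W^0(x',\tau+\eps)$ at scale $\eps$. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,1/4]$ and $\chi=1$ on $[1/2,\infty)$. Fix $\psi\in C_c^\infty(B_2)$ with $0\le\psi\le1$ and $\psi=1$ in $B_1$. In $\overline{H_\tau}\cap B_{10}$ we set
\[
W=\chi(t/\eps)W^0+(1-\chi(t/\eps))\overline W,\qquad V=\psi W,
\]
and we extend $V$ by zero to $\overline{H_\tau}$. By the Harnack inequality, the boundary values of $V$ are
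\begin{equation}\label{eq:trace}
V_{z_n}(z)=\psi(z)\big(\tfrac12\log\rho_\eps(z)+O(1)\big).
\end{equation}
Proposition~\ref{prop:known}(i) and Harnack chains give, for $F=W$,
\begin{equation}\label{eq:apriori}
\begin{gathered}
|F(x)|\le C\log\Big(2+\frac1{\eps+t}\Big),\qquad|\delta F|\le C\log\Big(2+\frac{|k|}{\eps+t\wedge t'}\Big),\\
[F]^2_{H^s(B_{t/2}(x))}\le Ct^{n-2s},\qquad|\nabla F|\le C/\eps\ \text{ if }t<\eps/4,
\end{gathered}
\end{equation}
where $x,y\in H_\tau\cap B_4$. The same bounds hold for $F=V$, since $|k|\log(2+1/r)\le C\log(2+|k|/r)$ for $|k|\le8$.

\subsection{Error estimates}

For a function $F$ of $(x,y,\tau)$ we abbreviate
\[
\cI[F]=\int_{-4}^4\iint_{H_\tau\times H_\tau}F\,\frac{\d x\d y}{|k|^{n+2s}}\d\tau .
\]
We write $\cI[F;P]$ if the integral is restricted to a set $P$. We use the weights
\[
\omega=(tt')^{s-1}(t'-t),\qquad\omega_1=(tt')^{s-1}\min\{|k|,t+t'\},\qquad\omega_2=(tt')^{s-1}(t+t'),
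\]
which satisfy $|\omega|\le\omega_1\le\omega_2$. We also set $\lambda=\log\big(2+\frac{|k|}{t\wedge t'}\big)$. The quadratic term which will absorb all errors is
\[
\cN^2=\cI\big[\lambda^{-1}\omega_2|\delta V|^2;\ |k|\le1\big].
\]
For $\ell>0$, direct integration over $\{\ell\le|k|\le2\ell,\ t'>0\}$ gives
\begin{equation}\label{eq:shell}
\int\omega_2\frac{\d k}{|k|^n}\le Ct^{s-1}(t+\ell)^s,\qquad\int\omega_1\frac{\d k}{|k|^n}\le Ct^{s-1}\ell^s .
\end{equation}
An additional factor $\lambda$ in the integrand costs a factor $\log(2+\ell/t)$.

\begin{lemma}\label{lem:errors}
The following quantities are bounded independently of $\eps$:
\begin{itemize}
\item[(a)] $\cI\big[\omega_2|k||\delta W|+\omega_2|k|^2W(x)^2+\omega_1|k||W(x)|;\ |k|\le1,\ x,y\in B_3\big]$;
\item[(b)] $\cI\big[\omega_2|\delta V|^2+\omega_1|\delta V|;\ |k|\le1,\ t\wedge t'\le3\eps\big]$;
\item[(c)] $\cI\big[\omega_1|\delta V|;\ |k|\ge1/4\big]$.
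\end{itemize}
Moreover, $\cN$ and $\cI[\omega_1|\delta V|]$ are finite for each $\eps$.
\end{lemma}

\begin{proof}
We use \eqref{eq:apriori} and \eqref{eq:shell} throughout.

(a) The last two terms, and the part $|k|\ge t/4$ of the first, are at most
\[
C\int_0^7t^{s-1}\log^2(2+1/t)\d t\int_0^1\ell^{1-s}\frac{\d\ell}\ell\le C .
\]
For the part $|k|<t/4$ we use the Cauchy--Schwarz inequality and the $H^s$ bound. A Whitney cube of $H_\tau$ of size $r$ contributes at most $Cr^{2s-1}(r^{n+2-2s})^{1/2}(r^{n-2s})^{1/2}=Cr^n$, and these terms are summable.

(b) By symmetry we may assume $t\le t'$. The pairs with $|k|\ge\eps/20$ contribute at most
\[
C\int_0^{3\eps}t^{s-1}\d t\int_{\eps/20}^\infty\ell^{-s}\log^2(2+\ell/\eps)\frac{\d\ell}\ell\le C .
\]
If $|k|<\eps/20$ and $t<\eps/8$, then $|\delta V|\le C|k|/\eps$. These pairs contribute at most
\[
C\eps^s\int_0^\eps\big(\eps^{s-2}\ell^{2-2s}+\eps^{-1}\ell^{1-s}\big)\frac{\d\ell}\ell\le C .
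\]
The remaining pairs are covered by $C\eps^{1-n}$ balls of radius comparable to $\eps$, at height comparable to $\eps$. Each ball contributes at most $C\eps^{n-1}$, by the $H^s$ bound.

(c) Since $V$ is supported in $B_2$, this is at most $C\int_0^6t^{s-1}\log(2+1/t)\d t\int_{1/4}^\infty\ell^{-1-s}\d\ell$.

The last claim follows from (b), (c) and the $H^s$ bound in $\{t\ge3\eps\}$.
\end{proof}

The next lemma allows us to change the point and the scale at which a slowly varying function is evaluated. Set
\[
R_-=\min\{t,t',|k|\},\qquad R_+=2(t+t')|k|/|k_n| .
\]

\begin{lemma}\label{lem:strong}
Let $D=D(x,t,k)$ satisfy $\|D(\cdot,t,k)\|_2\le\int_{R_-/2}^{2R_+}\beta(\ell)\frac{\d\ell}\ell$. Then
\[
\cI\big[|D|\,\omega_1|\delta V|;\ |k|\le1\big]\le C\cN .
\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, it suffices to bound
\[
\iint_{t,t'>0}\|D(\cdot,t,k)\|_2^2\,\nu(t,k)\d t\d k,\qquad\nu=\frac{\lambda\,\omega_1^2}{\omega_2|k|^{n+2s}} .
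\]
The density $\nu$ is homogeneous of degree $-n-1$ in $(t,k)\in\R^{n+1}$. In polar coordinates, Minkowski's inequality bounds the integral by
\[
C\|\beta\|_*^2\int_{\{t+|k|=1\}}\log^2(4R_+/R_-)\,\nu .
\]
On this surface, $\nu\le C|k|^{2-n-2s}$ near $k=0$, and $\nu\le C\lambda(tt')^{s-1}$ elsewhere. These bounds remain integrable after multiplication by powers of $\log t$, $\log t'$, $\log|k|$ and $\log|k_n|$.
\end{proof}

Now we replace the kernel by its profile. Fix a smooth function $\zeta=\zeta(|k|)$ with $\zeta=1$ for $|k|\le1/4$ and $\zeta=0$ for $|k|\ge1/2$.

\begin{lemma}\label{lem:weak}
We have
\[
\Big|\cI\big[\zeta\,m(x,|k|)^2\big(a(x,y)-\bar a(x,|k|,\theta)\big)\,\omega\,\delta V\big]\Big|\le C\cN .
\]
\end{lemma}

\begin{proof}
We integrate in $\tau$ first. All $\tau$-integrals below run over $|\tau|<4$, with positive heights. Set
\[
\cJ(x,y)=\int\omega\,\delta V\d\tau,\qquad\mathsf e(x,y)=\int\lambda^{-1}\omega_2|\delta V|^2\d\tau .
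\]
Then $\cN^2=\iint_{|k|\le1}|k|^{-2s}\mathsf e\d\fm$. By \eqref{eq:carleson}, it suffices to prove $\|\zeta|k|^{-2s}\cJ\|_\sigma\le C\cN$. Only pairs with $|k|\le1$ enter this norm. Since $\cJ$ is symmetric, we only need increments in $x$.

Let $|v|<|k|/4$. We claim that
\begin{equation}\label{eq:tauints}
\int\frac{\lambda\omega_1^2}{\omega_2}\d\tau\le C|k|^{2s},\qquad\int_{t\le3|v|}\lambda\omega_2\d\tau+\int_{t>2|v|}\frac{|v|^2}{t^2}\lambda\omega_2\d\tau\le C|k|^{2s}\Big(\frac{|v|}{|k|}\Big)^{s/2}.
\end{equation}
To see this, use $r=t\wedge t'$ as the variable, and note that $\omega_2\le Cr^{s-1}(r+|k|)^s$. The first integrand is at most $C\lambda r^{s-1}|k|^s$ for $r\le|k|$, and at most $C|k|^2r^{2s-3}$ for $r>|k|$. The other two integrals are at most
\[
C\int_0^\infty\min\{1,|v|/r\}^2\,r^{s-1}(r+|k|)^s\log(2+|k|/r)\d r\le C|v|^s|k|^s\log(|k|/|v|).
\]

The first bound in \eqref{eq:tauints} gives $|\cJ|^2\le C|k|^{2s}\mathsf e$. This controls the $L^2(\fm)$ part of the norm, as well as the increments of the factor $\zeta|k|^{-2s}$.

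To estimate $\cJ(x+v,y)-\cJ(x,y)$, we split the $\tau$-integral. Where $t\le2|v|$, we estimate the two terms separately. Where $t>2|v|$, the integrand is
\[
\big(\omega(x+v,y)-\omega(x,y)\big)\,\delta V-\omega(x+v,y)\big(V(x+v)-V(x)\big).
\]
There $|\omega(x+v,y)-\omega(x,y)|\le C\omega_2|v|/t$ and $|\omega(x+v,y)|\le C\omega_1$. By \eqref{eq:tauints} and the Cauchy--Schwarz inequality,
\begin{multline*}
\frac{|\cJ(x+v,y)-\cJ(x,y)|^2}{|k|^{2s}}\\
\le C\Big(\frac{|v|}{|k|}\Big)^{s/2}\big(\mathsf e(x,y)+\mathsf e(x+v,y)\big)+C\int_{t>2|v|}\omega_2(x,y)\,|V(x+v)-V(x)|^2\d\tau .
\end{multline*}
We integrate this against $|k|^{-2s}(|k|/|v|)^{2\sigma}|v|^{-n}\d v\d\fm$. The first term gives at most $C\cN^2$, because $2\sigma<s/2$. In the second term we integrate in $y$ first. By \eqref{eq:shell}, for $t>2|v|$,
\[
\int_{|k|>4|v|}\omega_2\Big(\frac{|k|}{|v|}\Big)^{2\sigma}\frac{\d k}{|k|^{n+2s}}\le C\,\frac{t^{2s-1}}{|v|^{2s}} .
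\]
The weight $\lambda^{-1}\omega_2$ of the pair $(x,x+v)$ is comparable to $t^{2s-1}$. So the second term also gives at most $C\cN^2$.
\end{proof}

\subsection{A flux formula}

For a pair with $k_n\ne0$, let $z=x-tk/k_n$ be the point where the line through $x$ and $y$ meets $\partial H_\tau$. Put
\[
b^\sharp=\tfrac12\big(b(z,t+\eps,\theta)+b(z,t'+\eps,\theta)\big).
\]
The following lemma is where the boundary values of $V$ appear.

\begin{lemma}\label{lem:flux}
There is $c_s>0$, depending only on $s$, such that
\[
\bigg|\cI[b^\sharp\omega\,\delta V]+c_s\int_{B_2}V_{z_n}(z)\d z\bigg|\le C\cN .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: One dimension.} Let $J(t,t')=(tt')^{s-1}(t'-t)|t'-t|^{-1-2s}$ on $(0,\infty)^2$. The number $c_s=2\iint_{t<\ell<t'}J\d t\d t'$ is positive and finite. By scaling, it does not depend on $\ell>0$. Writing $f(t')-f(t)=\int_t^{t'}f'$, we find
\begin{equation}\label{eq:1d}
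\iint J(t,t')\big(f(t')-f(t)\big)\d t\d t'=-c_sf(0)
\end{equation}
for compactly supported Lipschitz functions $f$ on $[0,\infty)$. On functions supported in a fixed compact subset of $(0,\infty)$, the left-hand side is continuous in $H^s$. Hence \eqref{eq:1d} also holds if $f$ is compactly supported, Lipschitz near $0$, and in $H^s_{\rm loc}(0,\infty)$.

\emph{Step 2: Decomposition into lines.} We parametrize $x=z+te_p$, $y=z+t'e_p$ and $\tau=z_n$. The Jacobian is $|t-t'|^{n-1}$, and $|k|=|t-t'||e_p|$. Put $V_p(t)=V_{z_n}(z+te_p)$ and $b_p(t)=b(z,t+\eps,\theta_p)$. As $b$ is even in $\theta$,
\[
\cI[b^\sharp\omega\,\delta V]=\int_{|z_n|<4}\int\iint J\,\frac{b_p(t)+b_p(t')}2\big(V_p(t')-V_p(t)\big)\d t\d t'\d\pi(p)\d z .
\]
For almost every $(z,p)$, we can apply \eqref{eq:1d} to $f=b_pV_p$. By the product rule for differences and the antisymmetry of $J$, the inner double integral equals
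\[
-c_s\,b_p(0)V_{z_n}(z)-\int_0^\infty V_p(t)\,U_p(z,t)\frac{\d t}t,\qquad U_p(z,t)=t\int_0^\infty J(t,t')\big(b_p(t')-b_p(t)\big)\d t' .
\]
All integrals converge absolutely, because $|b_p(t')-b_p(t)|\le C\min\{1,|t-t'|/\eps\}$.

By the normalization \eqref{eq:b}, $\int b_p(0)\d\pi=1$ and $\int U_p\d\pi=0$. We may therefore subtract from $V_p$ the function $V_0(t)=V_{z_n}(z+te_n)$, which corresponds to $p=0$. This gives
\begin{equation}\label{eq:fluxerror}
\cI[b^\sharp\omega\,\delta V]+c_s\int V_{z_n}(z)\d z=-\int\int_{|z_n|<4}\int_0^\infty\big(V_p(t)-V_0(t)\big)U_p(z,t)\frac{\d t}t\d z\d\pi(p).
\end{equation}

\emph{Step 3: The remainder.} We have $\|b_p(t')-b_p(t)\|_{L^2(\d z)}\le\big|\int_t^{t'}\beta_\eps(\ell)\frac{\d\ell}\ell\big|$, where $\beta_\eps(\ell)=\frac\ell{\ell+\eps}\beta(\ell+\eps)$. This function is bounded in $L^2(\d\ell/\ell)$, uniformly in $\eps$. With $t'=\varrho t$, Minkowski's inequality gives
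\[
\|U_p\|_{L^2(\d z\d t/t)}\le C\int_0^\infty\varrho^{s-1}|\varrho-1|^{-2s}|\log\varrho|\d\varrho\le C .
\]
Next, we claim that
\[
\|V_p-V_0\|^2_{L^2(\d z\d t/t)}=\int_{-4}^4\int_{H_\tau}\big|V(x+t(p,0))-V(x)\big|^2\frac{\d x}t\d\tau\le C|e_p|^2\cN^2 .
\]
If $|p|\le1/100$, we insert $V(y)$ and average over $y\in B_{t/50}(x)$. The claim follows, because $t^{-1-n}\le C\lambda^{-1}\omega_2|k|^{-n-2s}$ for the resulting pairs. The maps $x\mapsto x+t(p,0)$ form a group and preserve $\d x/t$. So the general case follows from the triangle inequality, in $C|e_p|$ steps.

Since $\int|e_p|\d\pi<\infty$, the right-hand side of \eqref{eq:fluxerror} is at most $C\cN$ in absolute value.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:core}]
\emph{Step 1: Testing the equation.} Let $\xi=\psi h'$ and $\eta=\xi h/u$. The function $\xi h$ is Lipschitz and supported in $B_2\cap\{t\ge\eps\}$, where $u$ is bounded below. Hence $\cE(u,\eta)=0$. For each pair,
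\[
\delta u\,\delta\eta=\xi(x)h(x)\Big(1-\frac{u(y)}{u(x)}\Big)+\xi(y)h(y)\Big(1-\frac{u(x)}{u(y)}\Big),
\]
where terms with $\xi=0$ are omitted. We integrate against $K\d x\d y\d\tau$ over $\R^n\times\R^n\times(-4,4)$, and distinguish three regions.

If $|k|>1$, then $\delta u\,\delta\eta\le(\xi h)(x)+(\xi h)(y)$. Since $\xi h\le Ct^{2s-1}$, this contributes at most $C$.

If $|k|\le1$ and $t'\le\eps/2$, then $\xi(y)=0$, and so $\delta u\,\delta\eta\le\delta\xi\,\delta h+\xi(x)h(y)$. The last term contributes at most $C\int_\eps^\infty t^{s-1}\eps^st^{-2s}\d t\le C$. The case $t\le\eps/2$ is symmetric.

On the remaining set $P=\{|k|\le1,\ t\wedge t'>\eps/2\}$ we have $u=he^W$. With $g(X)=e^X-1-X\ge0$,
\[
\delta u\,\delta\eta=\delta\xi\,\delta h-\big(\xi(x)h(y)-\xi(y)h(x)\big)\delta W-\big[\xi(x)h(y)g(\delta W)+\xi(y)h(x)g(-\delta W)\big].
\]
Let $\mathcal D\ge0$ be the integral of the square bracket over $P$. We have shown that
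\begin{equation}\label{eq:picone}
\cI\big[\big(\xi(x)h(y)-\xi(y)h(x)\big)\,\delta W\,a;\ P\big]+\mathcal D\le C+\iint_{|k|\le1}\bigg(\int_{-4}^4\delta\xi\,\delta h\d\tau\bigg)K\d x\d y .
\end{equation}

\emph{Step 2: The right-hand side is bounded.} Write $\delta\xi=\psi(x)\,\delta h'+h'(y)\,\delta\psi$. Since $h'=-\partial_\tau h$,
\[
\psi(x)\int_{-4}^4\delta h'\,\delta h\d\tau=\frac{\psi(x)}2\big((\delta h_{-4})^2-(\delta h_4)^2\big)\le C\psi(x)|k|^2 .
\]
Here we used that $h_{-4}$ is uniformly Lipschitz in $B_3$. Where $h'(y)\ne0$ we have $t'\ge\eps$, and therefore $|\delta h|\le C|k|^s$. Hence $\int h'(y)|\delta\psi||\delta h|\d\tau\le C|k|^{1+s}\1_{B_3}(x)$. Both bounds are integrable against $K$ on $\{|k|\le1\}$. So the right-hand side of \eqref{eq:picone} is at most $C$.

\emph{Step 3: The quadratic term.} We have $g(X)\ge cX^2/(1+|X|)$ and $|\delta W|\le C\lambda$. Thus, for $t\wedge t'\ge3\eps$, the square bracket is at least $c\,(\psi(x)\wedge\psi(y))\lambda^{-1}\omega_2|\delta W|^2$. Moreover,
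\[
|\delta V|\le(\psi(x)\wedge\psi(y))|\delta W|+C|k|\big(|W(x)|+|W(y)|\big).
\]
By Lemma~\ref{lem:errors}(a) and (b), it follows that $\cN^2\le C\mathcal D+C$.

\emph{Step 4: The linear term.} We write $\approx$ for equality up to an error of size $C(1+\cN)$. Let $j=h'(x)h(y)-h'(y)h(x)$. On $P$ we have $|j|\le C\omega_1$ and $h'(y)h(x)\le C\omega_2$, and
\[
\big(\xi(x)h(y)-\xi(y)h(x)\big)\delta W=j\,\delta V-\delta\psi\,\big(h'(y)h(x)\,\delta W+j\,W(y)\big).
\]
By Lemma~\ref{lem:errors}(a), the first term in \eqref{eq:picone} is $\approx\cI[j\,\delta V\,a;P]$. For $t\wedge t'\ge3\eps$,
\[
j=s(tt')^{s-1}\big(\tilde m(x,t)m(y,t')\,t'-\tilde m(y,t')m(x,t)\,t\big).
\]
Hence $|j-s\,m(x,|k|)^2\omega|\le C\omega_1D$, where
\[
D=|m(x,t)-m(x,|k|)|+|(\tilde m-m)(x,t)|+\max\{1,t/|k|\}\sum_{F\in\{m,\tilde m\}}|F(y,t')-F(x,t)| .
\]
By \eqref{eq:slow} and \eqref{eq:m}, $D$ satisfies the assumption of Lemma~\ref{lem:strong}. For $t\wedge t'\ge3\eps$, the same is true of
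\[
m(x,|k|)^2\,\bar a(x,|k|,\theta)-b^\sharp=(m^2\kappa-1)(x,|k|)\,b(x,|k|,\theta)+\big(b(x,|k|,\theta)-b^\sharp\big),
\]
because $|x-z|$, $|k|$, $t+\eps$ and $t'+\eps$ are at most $R_+$. By Lemma~\ref{lem:errors}(b) and (c), pairs with $t\wedge t'\le3\eps$ or $|k|\ge1/4$ can be added or removed at a bounded cost. We now apply Lemmas~\ref{lem:strong}, \ref{lem:weak}, \ref{lem:strong} and \ref{lem:flux}, in this order:
\begin{align*}
\cI[j\,\delta V\,a;P]&\approx s\,\cI\big[\zeta\,m(x,|k|)^2\,a\,\omega\,\delta V\big]\approx s\,\cI\big[\zeta\,m(x,|k|)^2\,\bar a(x,|k|,\theta)\,\omega\,\delta V\big]\\
&\approx s\,\cI[b^\sharp\omega\,\delta V]\approx-s\,c_s\int_{B_2}V_{z_n}(z)\d z .
\end{align*}

\emph{Step 5: Conclusion.} Inserting Steps 2--4 into \eqref{eq:picone}, we find
\[
s\,c_s\int_{B_2}V_{z_n}(z)\d z\ge c\,\cN^2-C\cN-C\ge-C .
\]
By \eqref{eq:trace}, $\int\psi\log\rho_\eps\ge-C$. Since $\int_{B_2}\log^+\rho_\eps\le\int_{B_2}\rho_\eps\le C$, the theorem follows.
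\end{proof}

\section{Green function estimates}\label{sec:green}

In Sections~\ref{sec:shift} and \ref{sec:weight}, $G_\tau$ is the Green function of $H_\tau$ for a kernel satisfying \eqref{eq:K}.

\subsection{Moving the boundary}\label{sec:shift}

\begin{lemma}\label{lem:shift}
There is $C_0$ such that, if $z\in\partial H_\tau$, $r>0$ and $y_n-\tau\ge|y-z|/2\ge C_0r$, then
\[
G_\tau(z+2re_n,y)\le C\,G_{\tau+r}(z+2re_n,y).
\]
\end{lemma}

\begin{proof}
Assume $z=0$ and $\tau=0$. Let $u=G_0(\cdot,y)$ and $x=C_1re_n$, where $1\ll C_1\ll C_0$. Let $Z$ be the position of the jump process when it leaves $H_r$. By the strong Markov property,
\[
u(x)-G_r(x,y)=\mathbb E_x[u(Z)],
\]
and $u(Z)=0$ unless $Z\in\Sigma=\{0<x_n\le r\}$. Put $r_i=2^iC_1r$ for $0\le i\le N$, where $|y|/200<r_N\le|y|/100$. By Proposition~\ref{prop:known}(i) and (ii),
\[
u\le C(r/r_i)^\gamma\,u(r_ie_n)\qquad\text{in }\Sigma\cap B_{8r_i}.
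\]
For $i=N$ this holds in all of $\Sigma$. Indeed, (ii) and (iv) give $u\le C(r/|y|)^\gamma|y|^{2s-n}$ in $\Sigma$, and $u(r_Ne_n)\asymp|y|^{2s-n}$.

As a function of the starting point, the probability that $Z\notin B_{4r_i}$ is regular harmonic in $H_r$. It is at most $1$, and it vanishes in $B_{4r_i}\setminus H_r$. We apply the boundary Harnack principle, first in $H_r$ and then in $H_0$:
\[
\mathbb P_x(Z\notin B_{4r_i})\le Cr_i^{n-2s}G_r(x,8r_ie_n)\le Cr_i^{n-2s}G_0(x,8r_ie_n)\le C\frac{u(x)}{u(r_ie_n)} .
\]
Summing over dyadic annuli gives $\mathbb E_x[u(Z)]\le CC_1^{-\gamma}u(x)\le u(x)/2$, if $C_1$ is large. Thus $G_0(x,y)\le2G_r(x,y)$. The Harnack inequality moves $x$ to $2re_n$.
\end{proof}

\subsection{Construction of the weight}\label{sec:weight}

\begin{theorem}\label{thm:weight}
Let $K$ satisfy \eqref{eq:K} and the Carleson condition. There is $w\in A_\infty(\R^n)$ such that, for all $z\in\R^n$, $0<r\le R$, and every positive solution $u$ in $(H_{z_n},B_{2R}(z))$,
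\begin{equation}\label{eq:growth}
\frac{u(z+re_n)}{u(z+Re_n)}\asymp\Big(\frac rR\Big)^s\Big(\frac{(w)_{r,z}}{(w)_{R,z}}\Big)^{1/2}.
\end{equation}
If $K$ is invariant under vertical translations, then $w$ can be chosen independent of $x_n$.
\end{theorem}

\begin{proof}
For large $j$ and $|z|,r\le2\sqrt j$, define
\[
F_j(z,r)=\frac{G_{z_n}(z+re_n,je_n)^2}{r^{2s}\,G_0(e_n,je_n)^2},\qquad w_j=F_j(\cdot,1/j).
\]
By Lemma~\ref{lem:shift}, monotonicity in the domain, and the Harnack inequality,
\begin{equation}\label{eq:doubling}
F_j(z_1,r_1)\asymp F_j(z,r)\qquad\text{if }|z_1-z|\le r\text{ and }r/2\le r_1\le r .
\end{equation}

Let $B=B_R(x_0)\subset B_{\sqrt j}$ with $R>100/j$, and put $\eps=1/(jR)$. Let $\rho_\eps$ be the function from Section~\ref{sec:hopf} for the coefficient $a(x_0+R\,\cdot,x_0+R\,\cdot)$. The boundary Harnack principle and \eqref{eq:doubling} give
\[
w_j(x_0+Rz)\asymp F_j(x_0+Rz,R)\,\rho_\eps(z)\asymp F_j(x_0,R)\,\rho_\eps(z),\qquad z\in B_1 .
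\]
By Theorem~\ref{thm:core} and Jensen's inequality,
\begin{equation}\label{eq:jensen}
\fint_Bw_j\le CF_j(x_0,R)\le C\exp\fint_B\log w_j\le C\fint_Bw_j .
\end{equation}
On balls of radius at most $100/j$, $w_j$ is comparable to a constant, by \eqref{eq:doubling}. So $w_j$ satisfies the reverse Jensen inequality $\fint_Bw_j\le C\exp\fint_B\log w_j$ on all balls in $B_{\sqrt j}$. This implies a reverse H\"older inequality on all balls in $B_{c\sqrt j}$, with an exponent $q>1$ and a constant independent of $j$ (see \cite[Section~7.3]{Gra14}).

Since $F_j(0,1)=1$, \eqref{eq:doubling} bounds $F_j(x_0,R)$ from above and below for each fixed ball. Hence a subsequence of $(w_j)$ converges weakly in $L^q_{\rm loc}$ to some $w$. The reverse H\"older inequality passes to the limit, so $w\in A_\infty$. By \eqref{eq:jensen}, for each ball we have $(w)_{R,x_0}\asymp F_j(x_0,R)$ for all large $j$ in the subsequence. This is \eqref{eq:growth} for $u=G_{z_n}(\cdot,je_n)$. The general case follows from the boundary Harnack principle.

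Suppose that $K$ is invariant under vertical translations. Then replacing $z$ by $z+he_n$ in $F_j$ amounts to moving the pole in the numerator to $(j-h)e_n$. By the Harnack inequality in the pole, $(w)_{r,z+he_n}\asymp(w)_{r,z}$, uniformly in $r,z,h$. Letting $r\to0$, we see that $w$ is comparable almost everywhere to $\int_0^1w(x',h)\d h$. We replace $w$ by this function.
\end{proof}

\subsection{Proofs of the main results}

By Proposition~\ref{prop:carleson}, Theorem~\ref{thm:weight} applies to $K^\Phi$. The map $\Phi$ preserves solutions, Green functions and the class $A_\infty$. It changes distances, and averages of doubling weights, by bounded factors. We may therefore work in the flat coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:green}]
Let $x,y\in H_\tau$ and $R=|x-y|/8$. Put $x^*=(x',\max\{x_n,\tau+R\})$, and define $y^*$ in the same way. We apply \eqref{eq:growth} to $G_\tau(\cdot,y)$ if $x^*\ne x$, and then to $G_\tau(x^*,\cdot)$ if $y^*\ne y$. Since $w$ is doubling, this gives
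\[
G_\tau(x,y)\asymp\Theta_\tau(x,|x-y|)\,\Theta_\tau(y,|x-y|)\,G_\tau(x^*,y^*).
\]
The points $x^*,y^*$ have height at least $R$, and $6R\le|x^*-y^*|\le10R$. By Proposition~\ref{prop:known}(i) and (iv), $G_\tau(x^*,y^*)\asymp R^{2s-n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:JK}]
Normalize $w=w(x')$ by $(w)_{1,0}=1$. We use \eqref{eq:growth} with a small fixed $R$, together with Proposition~\ref{prop:known}(i). This gives
\[
u(x)^2/d(x)^{2s}\asymp(w)_{d(x),x}\qquad\text{in }\Omega\cap B_{1/2}.
\]
Let $B'$ be the unit ball of $\R^{n-1}$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator in $\R^{n-1}$. Since $w\in A_\infty$, there is $\eta>0$ with $\int_{B'}(w^{1+\eta/2}+w^{-\eta/2})\le C$. For $x\in\Gamma(z)$, we have
\[
(w)_{d(x),x}\le C\mathcal M(w\1_{B'})(z'),\qquad(w)_{d(x),x}^{-\eta/4}\le C\mathcal M(w^{-\eta/4}\1_{B'})(z'),
\]
where the second bound uses Jensen's inequality. The claim follows, because $\mathcal M$ is bounded on $L^{1+\eta/2}$ and on $L^2$.
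\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The statement is local, and both classes are invariant under rotations. So we may assume that $D$ coincides with $\{x_n>\varphi(x')\}$ near the points under consideration. Fix $h'$, and let $w$ be the weight for the graph of $\varphi(\cdot-h')$. By \eqref{eq:growth} and the Harnack inequality, the conclusion holds at every Lebesgue point $z$ of $w$ with $0<w(z)<\infty$, for the translate whose boundary contains $z$. These points have full measure in $\R^n$. Thus the conclusion holds for almost every $(h_n,z')$.

By the boundary Harnack principle, the conclusion can be tested on the Green function of $D+h$, which is lower semicontinuous in $h$ and in its arguments. The set of good $(h,z')$ is therefore measurable, and Fubini's theorem applies.
\end{proof}

\subsection{Poisson kernel estimates}

The Poisson kernel of $\Omega_\tau$ is
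\[
P_\tau(x,z)=2\int_{\Omega_\tau}G_\tau(x,y)K(y,z)\d y .
\]

\begin{corollary}\label{cor:poisson}
In the setting of Theorem~\ref{thm:green}, for $x\in\Omega_\tau$ and $z\notin\overline{\Omega_\tau}$,
\[
P_\tau(x,z)\asymp\frac{d_\tau(x)^s}{d_\tau(z)^s\,|x-z|^n}\cdot\frac{\big((w)_{d_\tau(x),x}\,(w)_{d_\tau(z),z}\big)^{1/2}}{(w)_{|x-z|,x}} .
\]
\end{corollary}

\begin{proof}
In the flat coordinates, let $\bar z$ be the reflection of $z$ across $\partial H_\tau$, and let $r=d_\tau(z)$. For $y\in H_\tau$ we have $|y-z|\asymp r+|y-\bar z|$. If $|x-\bar z|\ge r/2$, then Proposition~\ref{prop:known}(i) gives $P_\tau(x,z)\asymp r^{-2s}G_\tau(x,\bar z)$. Since $|x-\bar z|\asymp|x-z|$, the claim follows from \eqref{eq:green}. If $|x-\bar z|<r/2$, both sides are comparable to $r^{-n}$, by Proposition~\ref{prop:known}(iv).
\end{proof}

\section{A counterexample for general kernels}\label{sec:counter}

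A general kernel can behave independently at different jump lengths. We use this freedom to place a corner near every point, at a sequence of scales.

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
Let $\Phi(x)=x+\dist(x_1,2\mathbb Z)e_n$ and $K^*(x,y)=|\Phi(x)-\Phi(y)|^{-n-2s}$. Let $r_j=2^{-j^2}$, and define
\[
K(x,y)=r_j^{-n-2s}K^*(x/r_j,y/r_j)\qquad\text{if }\sqrt{r_jr_{j+1}}<|x-y|\le\sqrt{r_jr_{j-1}},\quad j\ge1 .
\]
For larger $|x-y|$, set $K=K^*$. This kernel satisfies \eqref{eq:K} and is invariant under vertical translations.

Suppose that \eqref{eq:green} holds in the half-spaces $H_\tau$, for some positive $w\in L^1_{\rm loc}$. Let $z$ be a Lebesgue point of $w$ with $0<w(z)<\infty$. Change the first coordinate of $z$ to a nearest point of $2r_j\mathbb Z$, and call the resulting point $z_j$. Then $|z_j-z|\le r_j$. Hence $(w)_{\ell r_j,\,z_j+\ell r_je_n}\to w(z)$ for every fixed $\ell>0$.

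The kernels $K_j(x,y)=r_j^{n+2s}K(z_j+r_jx,z_j+r_jy)$ converge pointwise to $K^*$. Let $u^j$ and $u^*$ solve \eqref{eq:utau} with $\tau=0$, for $K_j$ and $K^*$ respectively. By \eqref{eq:green} and the boundary Harnack principle, for each $\ell\in(0,1)$ we have
\[
u^j(\ell e_n)\asymp\ell^s\qquad\text{for all large }j,
\]
with constants independent of $\ell$. Testing both equations with $u^j-u^*$ gives
\[
[u^j-u^*]^2_{H^s(\R^n)}\le C\iint|K_j-K^*|\,|\delta u^*|^2\d x\d y\longrightarrow0 .
\]
By Proposition~\ref{prop:known}(i), it follows that $u^*(\ell e_n)\asymp\ell^s$ for all $\ell\in(0,1)$.

On the other hand, near the origin $u^*\circ\Phi^{-1}$ is a positive solution for $(-\Delta)^s$ in the wedge $\{x_n>|x_1|\}$. The positive homogeneous $s$-harmonic function of this wedge has a degree $\gamma>s$, because the degree is strictly monotone in the cone \cite[Section~3]{BaBo04}. The boundary Harnack principle gives $u^*(\ell e_n)\asymp\ell^\gamma$, a contradiction.
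\end{proof}

\end{document}
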